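\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem*{theorem-non}{Theorem}
\newtheorem{lmm}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{context}[subsection]{Context}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hu}{\textup{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\mathcal{H}om}
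\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\perf}[1]{\textup{\textbf{Perf}}(#1)}
\newcommand{\cohb}[1]{\textup{\textbf{Coh}}^b(#1)}
\newcommand{\mf}[2]{\textup{\textbf{MF}}(#1,#2)}
\newcommand{\mfc}[2]{\textup{\textbf{MF}}^{\textup{coh}}(#1,#2)}

\title[Non commutative resolutions in all characteristics]{Matrix factorizations and non commutative resolutions of singularities in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every variety over a field, and every arithmetic scheme, has a non commutative resolution of singularities after multiplication by a graded affine space. As applications, after a purely transcendental extension of the base, every proper variety has a regular and proper $2$-periodic resolution, and the periodic derived category of every smooth proper variety over a $p$-adic field is a component of the generic fiber of a regular and proper dg category over the ring of integers.
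\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Matrix factorizations can trade singularities for extra variables. If $Z$ is cut out of a regular affine scheme $V$ by a regular sequence $g_1,\dots,g_m$, then, for a suitable potential $h$,
\begin{equation}\label{trade}
\mfc{Z}{h}\simeq \mf{V\times\mathbb{A}^m}{h+s_1g_1+\dots+s_mg_m}.
\end{equation}
This is the main equivalence of Pippi's paper \cite{pi}, which builds on \cite{or06} and \cite{bw}. It is used there to apply to a singular $Z$ theorems that need a regular ambient space. The same need appears in the non commutative approach to vanishing cycles and conductor formulas (\cite{brtv}, \cite{tv}), which starts from a regular model over a trait.

It is natural to ask whether an \emph{arbitrary} singular scheme $X$ can be replaced by a regular non commutative space which is proper and birational over $X$. In characteristic zero this follows from Hironaka's theorem, and much finer statements are due to Kuznetsov--Lunts \cite{kl} and Efimov \cite{ef}. In positive and mixed characteristic, resolution is known up to dimension three \cite{cp}. In higher dimension the usual substitutes each lack one of the three properties. The dg category $\cohb{X}$ is smooth over a perfect field \cite{lun}, but it is not proper over a singular $X$. A Galois alteration $X'\to X$ with group $G$ \cite{dj} is not birational. The stack $[X'/G]$ is birational to $X$ only up to an inseparable extension, and $\Oc_{X'}\rtimes G$ has infinite global dimension when the action is wild. Moreover, homological regularity of an ordinary order is a strong restriction on its centre \cite{svdb}.

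We show that the three properties can be obtained together, once variables $s_l$ as in \eqref{trade} are allowed.

\begin{theorem-non}\textup{\textbf{\ref{main}.}}
Let $A$ be a field or an excellent Dedekind domain, and let $X$ be an integral separated $A$-scheme of finite type with function field $K$. There exist a proper birational morphism $Y\to X$, variables $s=(s_1,\dots,s_m)$ of negative even degrees and a quasi-coherent sheaf $\Ac$ of dg $\Oc_Y[s]$-algebras such that:
\begin{enumerate}
\item $\Hu^*(\Ac)\simeq\Bc[s]$, where $\Bc$ is an $\Oc_Y$-order in a matrix algebra over $K$;
\item over a dense open subset, $\Ac$ is Morita equivalent to $\Oc_X[s]$;
\item $\Ac$ is regular; in particular, every dg $\Ac$-module whose cohomology is coherent over $\Oc_Y[s]$ is perfect;
\item if $A$ is a perfect field, $\Ac$ is locally smooth over $A$.
\end{enumerate}
\end{theorem-non}

Regularity is meant in the sense of Orlov \cite{or16}, see Definition \ref{def regular}. Localizing the graded affine space replaces the variables by a $2$-periodic structure. For a field or discrete valuation ring $(A,\mathfrak m)$ put $A(t)=A[t_2,\dots,t_m]_{\mathfrak m[t]}$, and let $u$ have degree $2$.

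\begin{theorem-non}\textup{\textbf{\ref{periodic}.}}
Let $A$ be a field or an excellent discrete valuation ring, and let $X$ be an integral proper $A$-scheme. There is a regular and proper dg category $\Tc$ over $A(t)[u^{\pm1}]$, linear over $X$, whose restriction to a dense open subset $X^\circ\subseteq X$ is $\perf{X^\circ}\otimes_AA(t)[u^{\pm1}]$.
\end{theorem-non}

\begin{theorem-non}\textup{\textbf{\ref{models}.}}
Let $A$ be an excellent discrete valuation ring whose fraction field $F$ has characteristic zero, and let $X_F$ be a connected smooth proper $F$-scheme. There is a regular and proper dg category over $A(t)[u^{\pm1}]$ whose generic fiber contains $\perf{X_F}\otimes_FF(t)[u^{\pm1}]$ as an admissible subcategory, and agrees with it over a dense open subset of $X_F$.
\end{theorem-non}

There is no restriction on the dimension, the residue characteristics or the singularities.

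The proof has two steps. Starting from a Galois alteration, we first find an order $\Bc$ in a matrix algebra over $K$ which is a \emph{non commutative complete intersection}. To do so we replace $G$ by a torsion free crystallographic group, and we undo the inseparable extension by a tower of Ore extensions. The equations $f_\alpha$ of $\Bc$ give a potential $\sum f_\alpha w_\alpha$, in which the $w_\alpha$ play the role of Eisenbud operators. We then add $\sum s_lg_l(w)$, where the $g_l$ are $G$-invariant and have no common zero except $w=0$. As \eqref{trade} suggests, this makes the Eisenbud operators nilpotent, and regularity follows. The degrees of the $s_l$ are negative, so $\Hu^0$ does not change and no Brauer class appears at the generic point.

\begin{ex}
The following is the model to keep in mind. Let $G=\Z/p=\langle\sigma\rangle$ act wildly on a regular ring $S$. Then $S\rtimes G$ is the hypersurface $\sigma^p=1$ in the ring $S\rtimes\Z$, which has finite global dimension. Adjoin freely an element $\xi$ of degree $-1$, commuting with $S\rtimes\Z$, with $d\xi=\sigma^p-1$. The cohomology of the resulting dg algebra is $(S\rtimes G)[s]$, where $s=\xi^2$. The corresponding potential is $(\sigma^p-1)w+sw^2$.
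\end{ex}

\begin{rmk}
Let us say what is not proved. Our resolutions are dg analogues of those of Van den Bergh \cite{vdb}: they are generically Morita trivial algebras. They are weaker than categorical resolutions in the sense of \cite{kl}, since we do not embed $\perf{X}$ fully faithfully, apart from the generic fiber in Theorem \ref{models}. We do not remove the variables $s$ or $t$, and we claim regularity, not smoothness, for $\Tc$. The recent preprint \cite{ti} announces a resolution theorem in positive characteristic; we make no use of it.
\end{rmk}

\begin{rmk}
Several ingredients are classical. Lemma \ref{group} is a form of a theorem of Auslander--Kuranishi \cite{ak}. The inductive step of Lemma \ref{ore field} is a relative version of Hochschild's differential extensions \cite{ho}. Koszul matrix factorizations are used as generators as in Dyckerhoff's work \cite{dy}, and the ghost arguments follow \cite{ro}. The idea of describing twisted group actions by potentials appears, for compact Lie groups, in \cite{ft}.
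\end{rmk}

\begin{center}\textit{Conventions and notations}\end{center}
\begin{itemize}
\item Degrees are cohomological. Modules are right modules unless otherwise stated, and dg categories are considered up to Morita equivalence.
\item $\langle P\rangle_d$ consists of the direct summands of objects admitting a filtration with $d$ graded pieces, each a finite sum of shifts of $P$.
\item A map is a \emph{$P$-ghost} if $\Hom^*(P,-)$ sends it to zero. The \emph{ghost lemma} says that a composite of $d$ such maps kills every map from an object of $\langle P\rangle_d$.
\item For a quasi-coherent sheaf of dg algebras $\Ac$ on $Y$, $\perf{Y,\Ac}$ is the dg category of locally perfect $\Ac$-modules.
\item An order is a coherent torsion free sheaf of algebras with the given generic fiber. $K(z)$ is the Koszul complex on a sequence $z$ of central elements.
\end{itemize}

\section{Regular dg algebras from matrix factorizations}

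\begin{defn}\label{def regular}
A dg category is \emph{regular} if its category of perfect modules equals $\langle P\rangle_d$ for some $P$ and $d$. For a dg algebra $C$ this means that $\perf{C}=\langle C\rangle_d$ for some $d$. A quasi-coherent sheaf of dg algebras $\Ac$ is regular if $\Ac(V)$ is regular for all $V$ in a basis of affine open subsets.
\end{defn}

The next lemma says that a regular dg algebra has a trivial category of singularities.

\begin{lmm}\label{sing zero}
Let $C$ be a regular dg algebra with $\Hu^*(C)$ noetherian.
\begin{enumerate}
\item Every left or right dg module with finitely generated cohomology is perfect.
\item If $\Sigma$ is a multiplicative set of central homogeneous cocycles of even degree, $\Sigma^{-1}C$ is regular.
\end{enumerate}
\end{lmm}
\begin{proof}
By duality, regularity is left-right symmetric. Let $\perf{C}=\langle C\rangle_d$ and let $N_0$ have finitely generated cohomology. Define $N_{j+1}$ as the cone of a map from a finite free module to $N_j$ which is surjective on cohomology. The maps $N_j\to N_{j+1}$ are $C$-ghosts. Hence $N_0$ is the homotopy colimit of the perfect modules $P_j=\operatorname{fib}(N_0\to N_j)$.

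By the ghost lemma, $N_0\to N_d$ vanishes on every $P_j$, so it factors through $\bigoplus_jP_j[1]$. The map $N_d\to N_{2d}$ kills all maps from this sum, for the same reason. Thus $N_0\to N_{2d}$ is zero, and $N_0$ is a summand of $P_{2d}$.

For (2), every perfect $\Sigma^{-1}C$-module is a summand of the localization of a perfect $C$-module.
\end{proof}

\begin{context}\label{context}
Let $Y$ be a noetherian scheme and $G$ a finite group. Let $\Uc$ be a quasi-coherent associative $\Oc_Y$-algebra with an $\Oc_Y$-linear action of $G$. Let $\Lc_1,\dots,\Lc_e$ be globally generated line bundles, and let $c_j\in\Hu^0(Y,\Uc\otimes\Lc_j)$ be central and $G$-invariant. We assume that $\Uc/(c)$ is coherent over $\Oc_Y$. We also assume that $Y$ has a basis of affine open subsets $V$, called \emph{small}, such that:
\begin{itemize}
\item $\Uc(V)$ is noetherian of finite global dimension;
\item the $\Lc_j$ are trivial on $V$, and $c_1,\dots,c_e$ is a regular sequence in $\Uc(V)$.
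\end{itemize}
We put $\Bc=(\Uc/(c))\rtimes G$.
\end{context}

\begin{lmm}\label{group}
There are a non empty finite $G$-set $I$ and an extension
\begin{equation*}
1\to M\to\Gamma\to G\to1,
\end{equation*}
where $M=\Z^I$ is the permutation module, such that $\Gamma$ has finite cohomological dimension.
\end{lmm}
\begin{proof}
Let $I$ be the disjoint union of a point and of the sets $G/C$, where $C$ runs over the subgroups of prime order. By Shapiro's lemma, $\Hu^2(G,\Z[G/C])\simeq\Hu^2(C,\Z)\ne0$. This isomorphism factors through restriction to $C$. Choose a class in $\Hu^2(G,M)$ which is non zero in each of these summands. The corresponding extension splits over no subgroup of prime order, so $\Gamma$ is torsion free. It contains $M$ with finite index, so $\operatorname{cd}\Gamma=|I|$ by Serre's theorem \cite[VIII.3.1]{br}.
\end{proof}

We write $M$ multiplicatively, with basis $(x_i)_{i\in I}$, and put $n=|I|$. Let $\Gamma$ act on $\Uc$ through $G$, and set
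\begin{equation*}
\Sc=\Uc\rtimes\Gamma,\qquad\text{so that}\qquad\Bc=\Sc/(x_i-1,\,c_j).
\end{equation*}
For $V$ small, $\Sc(V)$ is finite free over $\Uc(V)[M]$, hence noetherian. It has finite global dimension, because of the spectral sequence
\begin{equation*}
\Hu^a(\Gamma,\operatorname{Ext}^b_{\Uc(V)}(-,-))\Rightarrow\operatorname{Ext}^{a+b}_{\Sc(V)}(-,-).
\end{equation*}

We now define the potential. Let $\Vc=\Oc_Y^I\oplus\bigoplus_j\Lc_j^{-1}$, and place $\Vc$ in degree $2$ inside $\operatorname{Sym}\Vc$. Let $w_i$ be the basis of $\Oc_Y^I$ and let $v_j$ be a local generator of $\Lc_j^{-1}$. The group $G$ permutes the $w_i$ and fixes the $v_j$. For each $j$ choose finitely many global sections $\tau_{j,a}$ generating $\Lc_j^{2}$. Let $g_1,\dots,g_m$ be the list of invariant global sections
\begin{equation*}
\sigma_1(w)^2,\ \sigma_2(w),\ \dots,\ \sigma_n(w),\qquad\tau_{j,a}v_j^2
\end{equation*}
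of $\operatorname{Sym}\Vc$, where the $\sigma_i$ are the elementary symmetric polynomials. Each $g_l$ has polynomial degree $d_l\ge2$. Let $s_l$ be a variable of degree $2-2d_l<0$, fixed by $G$. In particular $s_1$ has degree $-2$. Put
\begin{equation*}
\Rc=\bigl((\Uc\otimes\operatorname{Sym}\Vc)[s]\bigr)\rtimes\Gamma,\qquad
W=\sum_{i}(x_i-1)w_i+\sum_jc_jv_j+\sum_ls_lg_l .
\end{equation*}
Then $W$ is a central global section of $\Rc$ of degree $2$. It lies in the two-sided ideal $J$ generated by $\Vc$, and $\Rc/J=\Sc[s]$. By a \emph{matrix factorization} we mean a quasi-coherent graded $\Rc$-module with an $\Rc$-linear endomorphism of degree $1$ whose square is $W$.

Let $w_\alpha$ run over all the $w_i$ and $v_j$, and let $f_\alpha$ be the corresponding element $x_i-1$ or $c_j$. Write each symmetric polynomial in our list as $\sum_i h_iw_i$, with homogeneous $h_i\in\Z[w]$. This gives an expression
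\begin{equation*}
W=\sum_\alpha a_\alpha w_\alpha,\qquad a_\alpha\equiv f_\alpha\pmod J,
\end{equation*}
in which the $a_\alpha$ have degree $0$, and all the $a_\alpha$ and $w_\alpha$ commute with one another. It need not be $G$-equivariant. Let $\theta_\alpha$ be the copy of $w_\alpha$ in $\bigwedge\Vc$, placed in degree $1$.

\begin{defn}\label{def A}
Let $E=\bigwedge\Vc\otimes_{\Oc_Y}\Rc$, with the operator
\begin{equation*}
\delta=\iota+\sum_\alpha a_\alpha\,\theta_\alpha\wedge(-),\qquad\iota=\sum_\alpha w_\alpha\frac{\partial}{\partial\theta_\alpha},
\end{equation*}
where $a_\alpha$ and $w_\alpha$ act by left multiplication on $\Rc$. This operator does not depend on the local generators $v_j$, and $\delta^2=W$. We put
\begin{equation*}
\Ac=\sEnd_{\Rc}(E),\qquad\Phi=\sHom_{\Rc}(E,-).
\end{equation*}
Thus $\Ac$ is a quasi-coherent sheaf of dg $\Oc_Y[s]$-algebras, and $\Phi$ is an exact functor from matrix factorizations to dg $\Ac$-modules.
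\end{defn}

\begin{lmm}\label{acyclic}
Let $C$ be a complex with a finite decomposition $C=\bigoplus C_j$ as a graded group. Suppose that $d=d'+d''$, with $d'(C_j)\subseteq C_{j-1}$ and $d''(C_j)\subseteq\bigoplus_{i\ge j}C_i$. If $\ker d'=\operatorname{im}d'$, then $C$ is acyclic.
\end{lmm}
\begin{proof}
The lowest component of a cocycle is killed by $d'$, so it has the form $d'b$. Subtracting $db$ raises the index of the lowest component. After finitely many steps we reach zero.
\end{proof}

\begin{prop}\label{cohomology}
Regard $\Sc[s]=\Rc/J$ as a matrix factorization with zero differential. Then $\Phi(\Sc[s])\simeq\Ac$ as dg $\Ac$-modules, and there is an isomorphism of graded $\Oc_Y[s]$-algebras $\Bc[s]\simeq\Hu^*(\Ac)$.
\end{prop}
\begin{proof}
Let $\pi:E\to\Rc/J$ be the projection on exterior degree $0$, followed by reduction modulo $J$. It is a closed morphism, and $(E,\iota)$ is the Koszul resolution of $\Rc/J$. Decompose the cone of $\Phi(\pi)$ by the exterior degree in the target, with $\Rc/J$ in degree $-1$. Lemma \ref{acyclic} shows that $\Phi(\pi):\Ac\to\Phi(\Sc[s])$ is a quasi-isomorphism.

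Left multiplication by $\lambda\in\Sc[s]$ is a closed endomorphism of $\Rc/J$. So there is a unique class $\rho(\lambda)\in\Hu^*(\Ac)$ with $\pi\rho(\lambda)=\lambda\pi$ in cohomology. By uniqueness, $\rho$ is a homomorphism of $\Oc_Y[s]$-algebras.

On a small open subset, $\Phi(\Sc[s])$ is the Koszul complex of the $f_\alpha$, acting on $\Sc[s]$ from the right. They form a regular central sequence in $\Uc[M]$, over which $\Sc[s]$ is free. The cohomology is therefore $\Bc[s]\cdot\pi$, and $\rho$ induces the required isomorphism.
\end{proof}

\begin{thm}\label{regular}
The sheaf of dg algebras $\Ac$ is regular.
\end{thm}
\begin{proof}
We work with sections over a small open subset $V$, which we omit from the notation. Let $\gamma$ be the global dimension of $\Sc[s]$. Consider the sequence
\begin{equation*}
z=(\sigma_1^2,\sigma_2,\dots,\sigma_n,v_1^2,\dots,v_e^2).
\end{equation*}
It is central in $\Rc$. Since $\Z[w,v]$ is finite free over $\Z[z]$, it is a regular sequence, and $J^\nu\subseteq(z)$ for some $\nu$. We shall prove that
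\begin{equation*}
\perf{\Ac}=\langle\Ac\rangle_{\nu(\gamma+1)}.
\end{equation*}

A matrix factorization $Q$ killed by $J$ is just a dg $\Sc[s]$-module. In this case $\iota$ does not contribute to the differential of $\Phi(Q)$. The exterior degree then gives a finite filtration of the complex $\Phi(Q)$, whose graded pieces are sums of shifts of $Q$. Hence $\Phi$ induces an exact functor on the derived category of $\Sc[s]$. The ring $\Sc[s]$ is noetherian with zero differential, so every dg module with finitely generated cohomology lies in $\langle\Sc[s]\rangle_{\gamma+1}$ \cite[Theorem 5.5]{abim}. By Proposition \ref{cohomology},
\begin{equation}\label{killed}
\Phi(Q)\in\langle\Ac\rangle_{\gamma+1}\quad\text{if $Q$ is finitely generated and $QJ=0$.}
\end{equation}

Every perfect $\Ac$-module is a summand of $\Phi(Q)$, where $Q$ is obtained from $E$ by finitely many shifts and cones. Such a $Q$ is finite free over $\Rc$. Let $D$ be the matrix of its differential. Applying the derivation $\partial/\partial s_l$ to $D^2=W$ gives
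\begin{equation*}
D\,\frac{\partial D}{\partial s_l}+\frac{\partial D}{\partial s_l}\,D=g_l .
\end{equation*}
So each $g_l$ is null-homotopic on $Q$. For each $j$ the $\tau_{j,a}$ generate the unit ideal of $\Oc_Y(V)$. Hence every member of $z$ is null-homotopic on $Q$, and $\Phi(Q)$ is a summand of
\begin{equation*}
\Phi(Q)\otimes K(z)\simeq\Phi(\overline Q),\qquad\overline Q=Q/Q(z).
\end{equation*}
The subobjects $\overline QJ^i$ filter $\overline Q$ with $\nu$ graded pieces, and \eqref{killed} applies to each of them.
\end{proof}

\begin{rmk}
The passage from $Q$ to $\overline Q$ is what remains here of \eqref{trade}. It replaces a free matrix factorization by a coherent one on the locus $g=0$, which is a nilpotent thickening of the regular algebra $\Sc[s]$.
\end{rmk}

\begin{prop}\label{smooth}
Assume that $Y$ is of finite type over a perfect field $k$. Then $\Ac(V)$ is a smooth dg $k$-algebra for every small $V$.
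\end{prop}
\begin{proof}
Put $B=\Bc(V)$ and $B^e=B^{\textup{op}}\otimes_kB$. Let $N=\tau_{\le0}\Ac(V)$, which is quasi-isomorphic to $\Ac(V)$, and let $C=N^{\textup{op}}\otimes_kN$. Then $\Hu^*(C)=B^e[s,s']$. We must show that $N$ is a perfect $C$-module.

Simple $B^e$-modules are finite dimensional over $k$. As $k$ is perfect, each is a summand of a tensor product of simple modules over the two factors. By Theorem \ref{regular} and Lemma \ref{sing zero}, each is therefore perfect over $C$.

The complex $N'=N\otimes^L_CB^e\simeq N\otimes K(s,s')$ has bounded and finitely generated cohomology. Let $S$ be a simple left $B^e$-module. The variables $s,s'$ act on it by zero, so $N'\otimes^L_{B^e}S=N\otimes^L_CS$ is a summand of
\begin{equation*}
N\otimes^L_C\bigl(S\otimes K(s,s')\bigr)\simeq N'\otimes^L_CS .
\end{equation*}
This is bounded, because $N'$ is bounded and $S$ is perfect over $C$.

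Now $B^e$ is a finite algebra over the noetherian ring $\Oc(V\times_kV)$. The boundedness just proved implies that $N'$ is perfect over $B^e$ at every maximal ideal of this ring. The locus where a given syzygy is projective is open, so $N'$ is perfect by quasi-compactness. Thus $N$ has finite Tor-amplitude over $C$. It is almost perfect, as its cohomology is bounded above and finitely generated in each degree. Hence it is perfect, by \cite[Propositions 7.2.4.17 and 7.2.4.23]{ha}.
\end{proof}

\section{The order attached to a Galois alteration}

We now produce Context \ref{context} on a birational model of any $X$. The geometric input is the following.

\begin{thm}[{\cite[Theorem 5.13, Corollary 5.15]{dj}}]\label{dejong}
Let $X$ be an integral quasi-projective scheme over a field or an excellent Dedekind domain, with function field $K$. There are a regular integral scheme $X'$ with function field $L$, a projective, surjective and generically finite morphism $X'\to X$, and a finite group $G$ of $X$-automorphisms of $X'$, such that $L^G$ is purely inseparable over $K$.
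\end{thm}

The generic fiber of $\Oc_{X'}\rtimes G$ is a matrix algebra over $L^G$. The next lemma lets us descend from $L^G$ to $K$. We write $U[u;\delta]$ for the Ore extension in which $ub-bu=\delta(b)$.

\begin{lmm}\label{ore field}
Let $K'/K$ be purely inseparable of degree $p^e$. There are $K$-algebras
\begin{equation*}
U_0=K',\qquad U_j=U_{j-1}[u_j;\delta_j]\quad(1\le j\le e),
\end{equation*}
with $\delta_j$ a $K$-linear derivation, and elements $b_j\in U_{j-1}$, such that the $c_j=u_j^p-b_j$ are central in $U_e$ and
\begin{equation*}
U_e/(c_1,\dots,c_e)\simeq\Mat_{p^e}(K).
\end{equation*}
\end{lmm}
\begin{proof}
Choose a tower $K'=K_0\supset\dots\supset K_e=K$ with steps of degree $p$. We construct $U_j$ by induction, with two properties. First, it is an Azumaya algebra, free of rank $p^{2j}$, over the polynomial ring $Z_j=K_j[c_1,\dots,c_j]$. Second, $U_j/(c)\simeq\End_{K_j}(T)$ for a vector space $T$.

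Write $K_j=K_{j+1}(y)$, and let $\partial=\partial/\partial y$ be the $K_{j+1}[c_1,\dots,c_j]$-linear derivation of $Z_j$. Then $\partial^p=0$ and $\ker\partial^{p-1}=\operatorname{im}\partial$. The Hochschild cohomology of $U_j$ over $Z_j$ vanishes in positive degrees. Consequently $\partial$ extends to a derivation $\delta$ of $U_j$, and the $Z_j$-linear derivation $\delta^p$ is inner, say $\delta^p=\ad b$.

Since $\delta$ commutes with $\delta^p$, the element $\delta(b)$ is central. Moreover $\partial^{p-1}\delta(b)=[b,b]=0$. After subtracting an element of $Z_j$ from $b$, we may thus assume that $\delta(b)=0$. Then $c_1,\dots,c_j$ and $c_{j+1}=u^p-b$ are central in $U_{j+1}=U_j[u;\delta]$, and this algebra is free of rank $p^{2j+2}$ over $Z_{j+1}$.

To see that it is Azumaya, consider its fiber over an algebraically closed field $\Omega$. The image of $U_j$ generates a subalgebra $\Mat_{p^j}(\Omega)\otimes\Omega[y]/(y-y_0)^p$, on which $\delta=1\otimes\partial+\ad b'$ for some $b'$. The whole fiber is $\Mat_{p^j}(\Omega)\otimes C$, where the centralizer $C$ has dimension $p^2$. It contains $y$ and $u-b'$, and $[u-b',y]=1$. Taking traces shows that a simple $C$-module has dimension divisible by $p$. Hence $C\simeq\Mat_p(\Omega)$.

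It remains to split the fiber at the origin. The derivation induced by $\delta$ on $\End_{K_j}(T)$ has the form $\ad\nabla$, where $\nabla$ is a $K_{j+1}$-linear operator on $T$ with $[\nabla,y]=1$. Then $\nabla^p$ is $K_j$-linear, and the image of $b$ differs from $\nabla^p$ by a scalar $\lambda\in K_j$. This scalar commutes with $\nabla$, so $\lambda\in K_{j+1}$. Replace $b$ by $b-\lambda$. Now $u\mapsto\nabla$ defines a homomorphism
\begin{equation*}
U_{j+1}/(c_1,\dots,c_{j+1})\to\End_{K_{j+1}}(T).
\end{equation*}
Both sides are central simple of the same dimension, so it is an isomorphism.
\end{proof}

\begin{prop}\label{order}
Let $A$ be a field or an excellent Dedekind domain, and let $X$ be an integral separated $A$-scheme of finite type with function field $K$. There are a proper birational morphism $Y\to X$, with $Y$ integral and quasi-projective over $A$, and data as in Context \ref{context} on $Y$, such that $\Bc$ is an order in a matrix algebra over $K$.

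If $\operatorname{char}K=0$, one can take $e=0$, $Y=X'/G$ and $\Uc=\nu_*\Oc_{X'}$, where $X'$ is regular and integral, $G$ acts faithfully and $\nu$ is the quotient map.
\end{prop}
\begin{proof}
By Chow's lemma we may assume that $X$ is quasi-projective. Take $X'$, $L$ and $G$ as in Theorem \ref{dejong}, and put $K'=L^G$ and $q=[K':K]$. The extension $L/K$ is normal, so $L=K'\otimes_KL_s$, where $L_s/K$ is Galois with group $G$.

The quotient $X'/G$ exists and is quasi-projective. Let $Y$ be its underlying space, with structure sheaf $\Oc_{X'/G}\cap K$. This sheaf contains $A$ and all $q$-th powers. It follows that $Y$ is a scheme of finite type over $A$, and that $X'/G\to Y$ is a finite homeomorphism. The $q$-th power of an ample line bundle on $X'/G$ descends to an ample line bundle $H$ on $Y$. The morphism $X'\to X$ factors through the finite surjection $\nu:X'\to Y$. Hence $Y\to X$ is proper, and it is birational by construction.

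Put $\Uc_0=\nu_*\Oc_{X'}$. If $q=1$, set $e=0$. Otherwise apply Lemma \ref{ore field}, and let $G$ act on $U_j\otimes_KL_s$ through $L_s$. We construct by induction $G$-stable quasi-coherent $\Oc_Y$-subalgebras $\Uc_j$ of the constant sheaf $U_j\otimes_KL_s$, of finite type and with that generic fiber.

Since $\Uc_{j-1}$ is of finite type and $\delta_j$ is $K$-linear, there is a non zero ideal $\mathfrak a\subseteq\Oc_Y$ such that
\begin{equation*}
\mathfrak a\,\delta_j(\Uc_{j-1})\subseteq\Uc_{j-1},\qquad\mathfrak a\,b_j\subseteq\Uc_{j-1}.
\end{equation*}
For $N\gg0$, a non zero section of $\mathfrak a\otimes H^N$ defines an effective Cartier divisor $\Delta_j$ such that $\Oc(-\Delta_j)\subseteq\mathfrak a$ and $\Oc(\Delta_j)$ is globally generated. Put
\begin{equation*}
\Uc_j=\bigoplus_{i\ge0}\Uc_{j-1}\cdot\Oc(-i\Delta_j)\,u_j^i,\qquad\Lc_j=\Oc(p\Delta_j).
\end{equation*}
If $\phi$ is a local equation of $\Delta_j$, then locally $\Uc_j=\Uc_{j-1}[\phi u_j;\phi\delta_j]$ and
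\begin{equation*}
\phi^pc_j=(\phi u_j)^p-\phi^pb_j .
\end{equation*}
So $c_j$ is a global section of $\Uc_j\otimes\Lc_j$, locally monic of degree $p$ in $\phi u_j$.

Let $\Uc=\Uc_e$. Call an affine open subset $V$ small if all the $\Delta_j$ are principal on it. Then $\Uc(V)$ is an iterated Ore extension of a regular ring of finite Krull dimension. It is thus noetherian of finite global dimension \cite[1.2.9, 7.5.3]{mr}. It is also free of rank $q$ over the polynomial ring $\Uc_0(V)[c_1,\dots,c_e]$. Hence $c$ is a regular sequence, and $\Uc/(c)$ is coherent and torsion free. Finally, the generic fiber of $\Bc$ is
\begin{equation*}
\Mat_q(K)\otimes_K(L_s\rtimes G)\simeq\Mat_q(K)\otimes_K\End_K(L_s).\qedhere
\end{equation*}
\end{proof}

\begin{thm}\label{main}
Let $A$ be a field or an excellent Dedekind domain, and let $X$ be an integral separated $A$-scheme of finite type with function field $K$. There exist a proper birational morphism $Y\to X$, variables $s=(s_1,\dots,s_m)$ of negative even degrees and a quasi-coherent sheaf $\Ac$ of dg $\Oc_Y[s]$-algebras such that:
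\begin{enumerate}
\item $\Hu^*(\Ac)\simeq\Bc[s]$, where $\Bc$ is an $\Oc_Y$-order in a matrix algebra over $K$;
\item over a dense open subset, $\Ac$ is Morita equivalent to $\Oc_X[s]$;
\item $\Ac$ is regular; in particular, every dg $\Ac$-module whose cohomology is coherent over $\Oc_Y[s]$ is perfect;
\item if $A$ is a perfect field, $\Ac$ is locally smooth over $A$.
\end{enumerate}
\end{thm}
\begin{proof}
Apply Definition \ref{def A} to the data of Proposition \ref{order}. Then (1) is Proposition \ref{cohomology}, (3) is Theorem \ref{regular} with Lemma \ref{sing zero}, and (4) is Proposition \ref{smooth}.

For (2), choose a dense affine open subset $X^\circ=\operatorname{Spec}R$ over which $Y\to X$ is an isomorphism and $\Bc$ is a matrix algebra. The matrix unit $e_{11}\in\Hu^0(\Ac(X^\circ))$ defines a summand $P$ of $\Ac(X^\circ)$ in the derived category. The module $\Ac(X^\circ)$ is a sum of copies of $P$, so $P$ is a compact generator. The structure map $R[s]\to\operatorname{REnd}(P)$ is a quasi-isomorphism, because $e_{11}\Bc(X^\circ)[s]e_{11}=R[s]$.
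\end{proof}

\section{Applications}

Throughout this section $(A,\mathfrak m)$ is a field or an excellent discrete valuation ring, and $X$ is an integral proper $A$-scheme. We keep the scheme $Y$ and the sheaf $\Ac$ constructed above. Note that $Y$ is now projective over $A$.

\subsection{Regular and proper periodic resolutions}
Let $\Sigma$ be the set of homogeneous elements of $A[s]$ which are not in $\mathfrak m[s]$. Put $u=s_1^{-1}$ and $t_l=s_l\,s_1^{1-d_l}$ for $l\ge2$. These have degrees $2$ and $0$, and
\begin{equation*}
\Sigma^{-1}A[s]=A(t)[u^{\pm1}].
\end{equation*}
Set $\Ac'=\Sigma^{-1}\Ac$ and $\Tc=\perf{Y,\Ac'}$. This dg category is linear over $\perf{X}$ through pullback to $Y$.

\begin{thm}\label{periodic}
The dg category $\Tc$ is regular, and proper over $A(t)[u^{\pm1}]$. Its restriction to a dense open subset $X^\circ\subseteq X$ is $\perf{X^\circ}\otimes_AA(t)[u^{\pm1}]$.
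\end{thm}
\begin{proof}
The last assertion follows from Theorem \ref{main}(2). By Theorem \ref{main}(1), the sheaf of morphisms between two objects of $\Tc$ has coherent cohomology over $\Oc_Y\otimes_AA(t)[u^{\pm1}]$. Since $Y$ is proper, its hypercohomology is finitely generated over $A(t)[u^{\pm1}]$. This graded ring has finite global dimension, so $\Tc$ is proper.

Embed $Y$ in $\mathbb P^a_A$, and let $\Gc=\bigoplus_{i=0}^a\Ac'(-i)$. By Beilinson's resolution of the diagonal, there is an integer $b$ such that $\Ac'(j)\in\langle\Gc\rangle_b$ for all $j\in\Z$. A composite of $b$ $\Gc$-ghosts therefore kills all maps from shifts of the $\Ac'(j)$. It follows that it is zero on cohomology sheaves.

Cover $Y$ by small open subsets $V_1,\dots,V_r$. By Theorem \ref{regular} and Lemma \ref{sing zero}(2), there is a $d$ with $\perf{\Ac'(V_i)}=\langle\Ac'(V_i)\rangle_d$ for all $i$. By the ghost lemma, a composite of $bd$ $\Gc$-ghosts in $\Tc$ vanishes on each $V_i$. If one map vanishes on an open subset and a second map vanishes on another, their composite vanishes on the union, by Mayer--Vietoris. Hence every composite of $bdr$ $\Gc$-ghosts in $\Tc$ is zero.

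Let $N_0\in\Tc$. By properness, we can define $N_{j+1}\in\Tc$ as the cone of a map to $N_j$ from a finite sum of shifts of $\Gc$ which is surjective on $\Hom^*(\Gc,-)$. The maps $N_j\to N_{j+1}$ are $\Gc$-ghosts, so $N_0\to N_{bdr}$ is zero. Thus $N_0\in\langle\Gc\rangle_{bdr}$.
\end{proof}

\subsection{Regular models over a trait}

\begin{thm}\label{models}
Let $A$ be an excellent discrete valuation ring whose fraction field $F$ has characteristic zero, and let $X_F$ be a connected smooth proper $F$-scheme. There is a regular and proper dg category over $A(t)[u^{\pm1}]$ whose generic fiber contains $\perf{X_F}\otimes_FF(t)[u^{\pm1}]$ as an admissible subcategory, and agrees with it over a dense open subset of $X_F$.
\end{thm}
\begin{proof}
By Nagata's theorem, $X_F$ is the generic fiber of an integral proper $A$-scheme $X$. Take $\Tc$ as in Theorem \ref{periodic}, with $e=0$, $Y=X'/G$ and $\Uc=\nu_*\Oc_{X'}$. Its generic fiber is $\Tc_F=\perf{Y_F,\Ac'}$, since both are generated by the restriction of $\Gc$. We shall construct a perfect $\Ac$-module $P$ on $Y_F$ whose derived endomorphism sheaf is $\Oc_{Y_F}[s]$.

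Let $N=|G|$, and let $M'\supseteq M$ be the lattice with basis $x_i^{1/N}$. The group $\Hu^2(G,M)$ is killed by $N$, so the inclusion $M\subseteq M'$ extends to an embedding $\Gamma\subseteq M'\rtimes G$ over $G$. Let $D$ be the graded ring obtained by completing $F[w,s]$ along $(w)$ in each degree. Put
\begin{equation*}
h_i=\sum_l\frac{s_l}{d_l}\,\frac{\partial g_l}{\partial w_i}.
\end{equation*}
These elements have degree $0$, lie in $(w)$ and are permuted by $G$. Euler's identity gives $\sum_ih_iw_i=\sum_ls_lg_l$. The binomial series defines a $G$-equivariant homomorphism
\begin{equation*}
M'\to(D^0)^\times,\qquad x_i^{1/N}\mapsto(1-h_i)^{1/N}.
\end{equation*}
Together with the diagonal action of $G$, it makes $Q=\nu_*\Oc_{X'_F}\otimes_FD$ a graded $\Rc$-module. The potential acts on it by $-\sum h_iw_i+\sum s_lg_l=0$. So $Q$, with zero differential, is a matrix factorization. Let $P=\Phi(Q)$.

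The sequence $w$ is regular on $Q$. Consider the chain map of degree $n$
\begin{equation*}
P\to Q/Q(w)=\nu_*\Oc_{X'_F}[s],\qquad\varphi\mapsto\varphi(\theta_1\wedge\dots\wedge\theta_n).
\end{equation*}
Decompose its cone by the negative of the exterior degree, with the target in position $-n-1$. The part of the differential that lowers this index is the differential of the augmented Koszul cochain complex of $w$ on $Q$, which is exact. By Lemma \ref{acyclic}, the map is a quasi-isomorphism.

A section $f$ of $\nu_*\Oc_{X'}$ acts on $E$ by left multiplication, and this closed endomorphism represents $\rho(f)$. Our quasi-isomorphism is linear for this action and for $F[s]$. Hence, up to shift, $\Hu^*(P)=\mathcal N[s]$, where $\mathcal N$ is a module over $\Bc=\nu_*\Oc_{X'_F}\rtimes G$ which is invertible over $\nu_*\Oc_{X'_F}$. Since $|G|$ is invertible in $F$, the module $\mathcal N$ is locally projective over $\Bc$, and
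\begin{equation*}
\sEnd_{\Bc}(\mathcal N)=(\nu_*\Oc_{X'_F})^G=\Oc_{Y_F}.
\end{equation*}
Therefore $P$ is perfect, and $\Oc_{Y_F}[s]\to\textup{R}\sEnd_{\Ac}(P)$ is a quasi-isomorphism.

The variety $Y_F$ has quotient singularities, which are rational, and $\mu:Y_F\to X_F$ is proper and birational with smooth target. Hence $\textup{R}\mu_*\Oc_{Y_F}=\Oc_{X_F}$. By the projection formula,
\begin{equation*}
\perf{X_F}\otimes_FF(t)[u^{\pm1}]\to\Tc_F,\qquad\mathcal F\mapsto\mu^*\mathcal F\otimes\Sigma^{-1}P,
\end{equation*}
is fully faithful. Its source is smooth and proper, and its target is proper, over the graded field $F(t)[u^{\pm1}]$. So its image is admissible. Finally, $\mathcal N$ is a projective generator wherever $G$ acts freely. The functor is therefore an equivalence over a dense open subset of $X_F$.
\end{proof}

\end{document}
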